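# On rough isometries of renewal processes and first-passage metrics

Claude

*Autonomous unpublished manuscript*

**Abstract.** Szegedy conjectured, and Basu and Sly proved, that two independent Poisson processes on the line are rough isometric. We solve the corresponding problem for arbitrary renewal processes. Two independent renewal processes with gap tails $F$ and $G$ are almost surely rough isometric if and only if, for some $M$ and all large $x$,
$$F(Mx)\le \frac{G(x)}{\log(e/G(x))}\qquad\text{and}\qquad G(Mx)\le \frac{F(x)}{\log(e/F(x))}.$$
Under mild assumptions, the same criterion classifies first-passage metrics on $\mathbb Z^d$ in every dimension. In particular, two independent first-passage metrics with exponential weights are rough isometric. Both results come from a general matching theorem. It also shows that two i.i.d. labelings of $\mathbb Z^d$ are rough isometric exactly when the waiting time for a matching label is in $L\log L$.

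## 1. Introduction

Coarse geometry regards two spaces as the same when distances in one can be read off from the other with bounded multiplicative and additive errors. The precise notion goes back to Gromov [8] and Kanai [9].

**Definition 1.1.** A map $T$ between metric spaces is a *rough isometry* if, for some $M\ge1$, every point of the target is within distance $M$ of the image and
$$M^{-1}\operatorname{dist}(x,y)-M\le \operatorname{dist}(Tx,Ty)\le M\operatorname{dist}(x,y)+M\qquad\text{for all }x,y.$$

It is natural to ask whether two independent samples of a random space are rough isometric. Abért raised this question for percolation clusters, and Szegedy and Benjamini for random subsets of $\mathbb Z^d$; see Peled [11] for the history. For Poisson processes on the line, Peled matched the first $n$ points with constants of order $\sqrt{\log n}$. Basu and Sly [5] obtained absolute constants, and they report an independent solution by Sidoravicius. Basu, Sidoravicius and Sly [4] extended the method of [5] to Lipschitz embeddings of Bernoulli fields in higher dimensions. In the other direction, Li, Yu and Zheng [10] showed that independent Bernoulli subsets of a product of two regular trees are not rough isometric.

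These results do not say which distributions allow a matching. Let $w$ be the conditional probability that a random local configuration, such as a gap, is matched by an independent one. The general one-dimensional theorem of [5] assumes $\mathbb P(w\le p)\le cp^{m+1}$, and is proved with $m=60000$. Already for lognormal gaps, $1/w$ has no finite moment of order greater than one.

We find the exact condition: $1/w$ must be in $L\log L$. This condition does not depend on the dimension. Together with Theorem 2.4 below, it leads to the complete classification of renewal processes and to a classification of first-passage metrics.

Section 2 states the results, and Section 3 proves three lemmas about waiting times and finite metrics. Section 4 deduces the classification theorems from the matching theorem, which is proved in Section 5.

## 2. Versions of the problem and main results

We write $|x|$ for the maximum norm and $B(x,r)$ for the closed cube of radius $r$. Points of $\mathbb Z^d$ are *sites*. Sites at distance $1$ are *neighbors*, and connectivity of sets of sites refers to this relation. *Edges* are the usual edges $\{x,x+e_i\}$. The constants $C,c>0$ may change from line to line.

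For $\theta>0$ and $t\in[0,1]$, put $\Lambda_\theta(t)=t/\log^\theta(e/t)$, with $\Lambda_\theta(0)=0$. Let $\mu,\nu$ be probability measures on $(0,\infty)$, with tails $F(x)=\mu(x,\infty)$ and $G(x)=\nu(x,\infty)$. Our criterion is that, for some $M>1$,
$$F(Mx)\le\Lambda_1(G(x))\quad\text{and}\quad G(Mx)\le\Lambda_1(F(x))\qquad\text{for all large }x.\tag{2.1}$$

The *renewal process* with gap law $\mu$ is the range of the two-sided random walk through $0$ with step law $\mu$. It carries the metric of $\mathbb R$.

**Theorem 2.1.** *Let $\mu,\nu$ be arbitrary. Independent renewal processes with these gap laws are a.s. rough isometric if (2.1) holds, and a.s. not rough isometric otherwise.*

The *first-passage metric* with law $\mu$ is the shortest-path metric on $\mathbb Z^d$ when the edges have i.i.d. weights of law $\mu$. For $d\ge2$, small weights also affect the coarse geometry. We therefore assume that
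$$\mu,\nu\text{ are supported away from }0,\quad\text{or}\quad \mu(0,t]\asymp\nu(0,t]\asymp t^\gamma\ \text{ as }t\to0,\text{ for some }\gamma>0.\tag{2.2}$$

**Theorem 2.2.** *Let $d\ge2$, and let $\mu,\nu$ have finite means and satisfy (2.2). Independent first-passage metrics on $\mathbb Z^d$ with these laws are a.s. rough isometric if (2.1) holds, and a.s. not rough isometric otherwise.*

Here are some consequences.

- A renewal process is rough isometric to an independent Poisson process if and only if $e^{-Cx}\le F(x)\le e^{-cx}$ for large $x$.
- Two independent first-passage metrics with exponential weights are rough isometric in every dimension. The same holds for uniform weights and for any fixed gamma law.
- A renewal process with tail $x^{-(\log\log x)^\beta}$ is rough isometric to an independent copy if and only if $\beta\ge1$. Lognormal gaps satisfy the criterion, and power laws never do.

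The next version of the problem explains the form of (2.1). Let $S$ be a separable metric space. Let $X=(X_x)$ and $Y=(Y_x)$ be independent i.i.d. labelings of $\mathbb Z^d$, with laws $\mu,\nu$ on $S$.

**Definition 2.1.** The labelings are *rough isometric* if there is a rough isometry $T$ of $\mathbb Z^d$ such that $\{(Tx,X_x)\}$ and $\{(y,Y_y)\}$ are at finite Hausdorff distance in $\mathbb Z^d\times S$.

Let $w_m(s)$ and $w'_m(s)$ be the $\nu$-measure and the $\mu$-measure of the closed ball of radius $m$ about $s$. Thus $1/w_m(s)$ is the mean waiting time in $Y$ for a label close to $s$.

**Theorem 2.3.** *For every $d\ge1$, the labelings are a.s. rough isometric if, for some $m$,*
$$\int\frac1{w_m}\log\frac e{w_m}\,d\mu+\int\frac1{w'_m}\log\frac e{w'_m}\,d\nu<\infty,\tag{2.3}$$
*and a.s. not rough isometric otherwise.*

**Remark 2.1.** Any positive power of the logarithm gives an equivalent condition (Lemma 3.1), but the logarithm cannot be omitted. To see this, let the gaps take the values $2^k$, $k\ge0$, and put $u_k=\mathbb P(\text{gap}\ge2^k)$. Take $u_{k+1}/u_k=2^{-i}$ when $2^{i^2}\le k<2^{i^2}+i$, and $u_{k+1}/u_k=2^{-k-1}$ otherwise. These ratios are summable, so the waiting time for a gap within a factor $2$ of an independent gap has finite mean. However, $u_{k+m}/u_k=2^{-im}$ at $k=2^{i^2}$ for $i\ge m$, so (2.1) fails.

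The positive parts of all three theorems follow from one construction. Now let $S$ be any measurable space and $O\subset S$ a measurable set. Labels in $O$ are *ordinary* and the others are *rare*. For each finite connected set $\Gamma$ of sites, fix a measurable relation on $S^\Gamma\times S^\Gamma$, called *compatibility*, consistently under translations of $\Gamma$. Put
$$w_\Gamma(s)=\nu^\Gamma\{t:(s,t)\text{ is compatible}\},\qquad w'_\Gamma(t)=\mu^\Gamma\{s:(s,t)\text{ is compatible}\}.$$

**Definition 2.2.** A *patch* of a map $g:\mathbb R^d\to\mathbb R^d$ is a finite connected set $\Gamma$ such that, for some $v\in\mathbb Z^d$:

1. $g(x)=x+v$ for all $x$ within distance $10$ of $\Gamma$;
2. $\Gamma$ is a component of $\{x:X_x\text{ or }Y_{x+v}\text{ is rare}\}$;
3. $(X_x)_{x\in\Gamma}$ and $(Y_{x+v})_{x\in\Gamma}$ are compatible.

Set $K=200d$ and $\Psi(u)=u\log^K(eu)$. Note that $\Psi(uv)\le\Psi(u)\Psi(v)$ for $u,v\ge1$.

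**Theorem 2.4.** *There is $\varepsilon=\varepsilon(d)>0$ with the following property. Suppose that, for every finite connected $\Gamma$,*
$$\int_{(S\setminus O)^\Gamma}\Psi(1/w_\Gamma)\,d\mu^\Gamma\le\varepsilon^{|\Gamma|},\qquad \int_{(S\setminus O)^\Gamma}\Psi(1/w'_\Gamma)\,d\nu^\Gamma\le\varepsilon^{|\Gamma|}.\tag{2.4}$$
*Then a.s. there is a homeomorphism $g$ of $\mathbb R^d$ such that $g-\mathrm{id}$ is $\frac12$-Lipschitz, the patches of $g$ cover the rare sites of $X$, and their images cover the rare sites of $Y$.*

**Open Question.** What replaces Theorem 2.2 when (2.2) fails or a mean is infinite?

## 3. Waiting times and finite metrics

We first show that the power of the logarithm is immaterial. In the setting of Theorem 2.3, put
$$\pi_m(t)=\max\big(\mu\{w_m\le t\},\ \nu\{w'_m\le t\}\big).$$

**Lemma 3.1.**

(a) *Replacing $\Lambda_1$ in (2.1) by any $\Lambda_\theta$ gives an equivalent condition.*

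(b) *The following are equivalent: (i) (2.3) holds for some $m$; (ii) $\pi_m\le\Lambda_\theta$ near $0$, for some $m$ and $\theta$; (iii) $\int\Psi(1/w_m)\,d\mu+\int\Psi(1/w'_m)\,d\nu<\infty$ for some $m$.*

(c) *If $\mu,\nu$ satisfy (2.1), then their images under $s\mapsto\log\max(s,1)$ satisfy (2.3).*

*Proof.* The function $\Lambda_\theta$ is increasing, and its third iterate is at most $\Lambda_{3\theta}$. Applying the two inequalities of (2.1) alternately therefore replaces $(M,\theta)$ by $(M^3,3\theta)$. This proves (a).

For (b), suppose that $w_{3m}(s)\le t$. Every $s'$ within $2m$ of $s$ has $w_m(s')\le t$, so $w'_{2m}(s)\le\pi_m(t)$. In the same way, $w_m(s)\le\pi_m(\pi_m(t))$. With the symmetric argument, this gives $\pi_{3m}\le\pi_m\circ\pi_m\circ\pi_m$. So in (ii) we may take $\theta\ge K+2$, and a dyadic summation gives (iii). Clearly (iii) implies (i), and Markov's inequality shows that (i) implies (ii) with $\theta=1/2$.

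For (c), note that (2.1) gives $\nu(s/M^2,s]\ge G(s/M^2)/2$ for large $s$. If the left side is at most $t$, then $\mu[s,\infty)\le F(s/M)\le\Lambda_1(2t)$. Such points $s$ therefore have total $\mu$-measure at most $\Lambda_1(2t)$. On the remaining bounded range, $w_m\ge1/2$ once $m$ is large. By symmetry, (ii) holds with $\theta=1/2$. ∎

The logarithm is needed because two rare labels can be separated by many inequivalent distances. The next lemma exploits this.

**Lemma 3.2.** *Mark the sites of $2\mathbb Z^d$ independently with probability $a$, and put $\lambda=\log(e/a)$. With probability tending to $1$ as $a\to0$, there are marked sites $u,u'$ with*
$$a^{-1/(5d)}\le|u-u'|\le|u|,\qquad |u|^d|u-u'|^d\le a^{-2}\lambda^{-3/4}.$$
*If $a>\Lambda_{1/4}(t)$, these sites satisfy*
$$|u|^d|u-u'|^d\,t^2\le\lambda^{-1/4}.\tag{3.1}$$

*Proof.* Let $D$ run over the powers of $2$ in $[a^{-1/(4d)},a^{-1/(2d)}]$. There are at least $c\lambda$ of them. Put $N_D=(a^{-2}\lambda^{-3/4})^{1/d}/D$, which is much larger than $D$.

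The cubes $(N_D/2,N_D]^d$ are disjoint, and each contains $c(N_D/D)^d$ disjoint cubes of side $D$. Each small cube contains two marks at distance at least $D/3$ with probability at least $c(aD^d)^2$. These events are independent, and their probabilities sum to at least $c\lambda^{1/4}\to\infty$. Finally, $a>\Lambda_{1/4}(t)$ implies $t\le a\lambda^{1/4}$, which gives (3.1). ∎

The last lemma will handle small edge weights. Two weightings of a finite edge set are *$M$-close* if their path metrics $\delta,\delta'$ on the graph formed by these edges satisfy $\delta\le M(\delta'+1)$ and $\delta'\le M(\delta+1)$.

**Lemma 3.3.** *There is $C_1=C_1(d)$ such that, for any set $E$ of $n$ edges of $\mathbb Z^d$, the weightings in $(0,1]^E$ fall into at most $C_1^n$ classes, with any two in the same class $C_1$-close.*

*Proof.* We use the spanner theorem of [2]. For each integer $p\ge1$, a weighted graph on $N$ vertices has a subgraph with $O(N^{1+1/p})$ edges in which distances are stretched by at most $2p+1$. We take $p=8d$.

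Let $V$ be the vertex set of $E$. Put $s_0=1$ and $s_k=2^{2^k}$ for $k\ge1$. Given a site $y$, let $V_k$ consist of those $v\in V$ for which some coordinate of $v-y$ is divisible by $s_k$. Then $V=V_0\supset V_1\supset\cdots$. For any $k_*$, averaging over $y$ modulo $s_{k_*}$ gives a $y$ with
$$\sum_{k\le k_*}s_k^{3/4}|V_k|\le Cn,$$
where $C$ does not depend on $k_*$. Take $k_*$ so large that this forces $V_{k_*}=\emptyset$.

A *$k$-cube* is a closed cube of the grid $y+s_k\mathbb Z^d$, where $1\le k\le k_*$. Given a weighting and a $k$-cube $Q$, form a graph on the $N$ points of $V_{k-1}\cap Q$. Join two points if $E$ connects them inside $Q$. Give this link their distance inside $Q$, rounded up to a multiple of $2^{-k}$. Record a spanner of this graph, with its lengths.

The spanner has at most $CNs_{k-1}^{1/4}$ links, and there are at most $s_k^C$ choices for each link and its length. Over all $k$ and $Q$, the number of possible records is thus at most $\exp(C\sum_k s_{k-1}^{3/4}|V_{k-1}|)\le e^{Cn}$. Put weightings with equal records in the same class.

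Take a geodesic for one weighting, and let $m<k_*$ be the largest index for which it meets $V_m$. Cut it at its first and last visits to $V_1,\dots,V_m$. Each piece lies in a $k$-cube and has its endpoints in $V_{k-1}$, and each $k$ is used at most twice. For any weighting with the same record, a piece of length $l$ can be replaced by a path of length at most $(2p+1)(l+2^{-k})$. Summing over the pieces proves the lemma. ∎

## 4. Proof of the classification theorems

Let $g$ be as in Theorem 2.4, so that $g$ and $g^{-1}$ are $2$-Lipschitz. Let $Tx$ and $T'y$ be sites nearest to $g(x)$ and $g^{-1}(y)$. If a site $x$ lies in no patch, then $X_x$ is ordinary and one of the following holds:

(α) $g$ is an integer translation on $B(x,2)$, and $Y_{g(x)}$ is ordinary;

(β) $X$ is ordinary throughout $B(x,4)$, and $Y$ is ordinary throughout $B(g(x),4)$.

Indeed, (α) holds if $x$ is within distance $8$ of a patch, and (β) holds otherwise. The symmetric statement holds for $g^{-1}$.

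### 4.1. Proof of Theorem 2.3

Assume (2.3), and take $m$ as in Lemma 3.1(b)(iii). Call two label vectors compatible if their coordinates are pairwise within distance $m$. Since $\Psi$ is submultiplicative, (2.4) holds when $O$ is a large ball. On patches, $T$ moves labels by at most $m$. Off the patches and their images, $T$ and $T'$ send ordinary labels to ordinary labels. Since $O$ is bounded, $T$ is as required.

Conversely, suppose that the labelings are rough isometric with positive probability. Then, for some $m$, with positive probability there is a $T$ for which the constant, the Hausdorff distance and $|T0|$ are all less than $m$. We must have $\mu\{w_m=0\}=0$, since otherwise a.s. some label of $X$ has no partner in $Y$. Hence $a=\mu\{w_m\le t\}$ tends to $0$ with $t$.

Suppose that $a>\Lambda_{1/4}(t)$ along a sequence $t\to0$. Mark the sites where $w_m(X_x)\le t$, and choose $u,u'$ by Lemma 3.2. If $T$ exists, there are distinct sites $y,y'$ with $|y|\le C|u|$ and $|y-y'|\le C|u-u'|$ whose $Y$-labels are within $m$ of $X_u,X_{u'}$. Given $X$, this has probability at most $C|u|^d|u-u'|^dt^2$. By (3.1) this tends to $0$, a contradiction.

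By symmetry, $\pi_m\le\Lambda_{1/4}$ near $0$ for some $m$. Lemma 3.1 now gives (2.3). ∎

### 4.2. Sufficiency in Theorem 2.2

In this subsection and the next, we also allow $d=1$. In that case we assume that the weights are at least $1$, but make no assumption on their means. We write $\delta_X,\delta_Y$ for the two metrics.

Label a site $x$ by the weights of the edges $\{x,x+e_i\}$, $1\le i\le d$. Let $E(\Gamma)$ be the set of these edges for $x\in\Gamma$. Take $O=(\theta_-,\theta_+]^d$, and call two label vectors compatible if they are $M_2$-close on $E(\Gamma)$. We show that (2.4) holds for suitable $\theta_-,\theta_+,M_2$. By symmetry, we treat only the first integral.

Fix $\varepsilon_1\in(0,1)$. Call a weight *low*, *middle* or *high* according as it lies in $(0,\theta_-]$, $(\theta_-,\theta_+]$ or $(\theta_+,\infty)$.

*High weights.* Let $w_+(s)=\nu[e^{-m}s,e^ms]$. By Lemma 3.1, we can choose $m$, and then $\theta_+>e^m$, so that
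$$\int_{(\theta_+,\infty)}\Psi(1/w_+)\,d\mu\le\varepsilon_1.\tag{4.1}$$

*Low weights.* For a weighting $\tau$ of a set of $n\ge1$ edges, let $w_-(\tau)$ be the $\nu^n$-measure of the weightings that are $M_1$-close to it. We claim that, for suitable $\theta_-<1$ and $M_1$, every such edge set satisfies
$$\int_{(0,\theta_-]^n}\Psi(1/w_-)\,d\mu^n\le\varepsilon_1^n.\tag{4.2}$$
This is trivial if the laws are supported away from $0$. Otherwise, choose $b>1$ and $k_0\ge1$ so that $I_k=(b^{-k-1},b^{-k}]$ satisfies $\mu(I_k)\asymp\nu(I_k)\asymp b^{-\gamma k}$ for $k\ge k_0$. Put $\theta_-=b^{-k_0-k_1}$. The *type* of $\tau$ is the vector $(k_e)$ with $\tau_e\in I_{k_e}$. Divide the types into classes by applying Lemma 3.3 to $(b^{-k_e})$.

Let $P$ be the $\mu^n$-measure of the low weightings whose type is in the class of the type of $\tau$. If $M_1$ is large in terms of $k_1$, then
$$w_-(\tau)\ge(cb^{\gamma k_1})^nP\qquad\text{and}\qquad w_-(\tau)\ge(cn^{-\gamma})^n,$$
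with $c$ independent of $k_1$. For the first bound, subtract $k_1$ from all coordinates of every low type in the class. For the second, use the single type $\min(k_e,k_0+\lceil\log_bn\rceil)$. This changes each weight by at most a factor $b$ and an additive $1/n$.

The second bound gives $\log^K(e/w_-)\le C^n$. By the first, each class then contributes at most $(Cb^{-\gamma k_1})^n$ to (4.2). There are at most $C_1^n$ classes, so (4.2) holds for large $k_1$.

*Verification of (2.4).* We may assume that $\nu(\theta_-,\theta_+]\ge1/2$. Given the $X$-weights on $E(\Gamma)$, require the $Y$-weights to be $M_1$-close to them on the low edges, middle on the middle edges, and within a factor $e^m$ on the high edges.

The two weightings are then $M_2$-close, with $M_2$ independent of $\Gamma$. Indeed, successive runs of low edges along a path are separated by an edge whose weight exceeds $\theta_-$ in both weightings, and this absorbs the additive errors.

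If all sites of $\Gamma$ are rare, at least $|\Gamma|$ edges are low or high. Sum over the divisions of $E(\Gamma)$ into the three kinds, and use (4.1), (4.2) and submultiplicativity. This bounds the integral in (2.4) by $(3\Psi(2))^{d|\Gamma|}\varepsilon_1^{|\Gamma|}$, which suffices for small $\varepsilon_1$.

*The rough isometry.* Apply Theorem 2.4. Distinct patches neither meet nor contain neighboring sites. Hence an $X$-geodesic splits into runs inside sets $E(\Gamma)$, separated by edges belonging to sites outside all patches. By compatibility, $T$ sends the endpoints of a run of length $l$ to points at $\delta_Y$-distance at most $M_2(l+1)$. Each remaining edge has weight greater than $\theta_-$, and by (α) or (β) the images of its endpoints are at bounded distance. Thus
$$\delta_Y(Tx,Tx')\le C(\delta_X(x,x')+1).$$
The symmetric bound holds for $T'$. By (α) and (β), $T'T$ and $TT'$ move points a bounded distance in $\delta_X$ and $\delta_Y$, respectively. So $T$ is a rough isometry. ∎

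### 4.3. Necessity in Theorem 2.2

Suppose that the metrics are rough isometric with positive probability. Then there are $M>1$ and an event $\Omega$ of positive probability on which there are maps $f$ from the first space to the second, and $f'$ back, with these properties:

- each sends points at distance $l$ to points at distance at most $M\max(l,1)$;
- each sends $0$ within distance $M$ of $0$;
- $f'f$ and $ff'$ move points by at most $M$.

If $d=1$, put $k=1$. Call $u$ *$x$-marked* if $\{u,u+1\}$ has $X$-weight greater than $x$. An *$x$-barrier at $y$* is the edge $\{y,y+1\}$, provided its $Y$-weight is greater than $x$.

If $d\ge2$, put $k=2d$. Call $u$ *$x$-marked* if all edges at $u$ have $X$-weight greater than $x$. An *$x$-barrier at $y$* is a finite minimal edge cutset between $y$ and infinity, all of whose $Y$-weights are greater than $x$.

A site is $x$-marked with probability $F(x)^k$. For $d\ge2$, there are at most $C^n$ minimal cutsets of size $n$ around a site, and none of size less than $2d$. So in every dimension, for large $x$, the expected number of barriers at $y$ is at most $CG(x)^k$. The probability of disjoint barriers at two given sites is at most $CG(x)^{2k}$.

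On $\Omega$, an $Mx$-marked site $u$, with $x\ge1$, produces an $x$-barrier:

- If $d=1$, there is a barrier between $f(u)$ and $f(u+1)$. Otherwise $f'$ would give a chain from $u$ to $u+1$ with steps at most $Mx$.
- If $d\ge2$, every site joined to $f(u)$ by edges of $Y$-weight at most $x$ is sent to $u$ by $f'$. These sites lie within $\delta_Y$-distance $M$ of $f(u)$. They form a finite set whose boundary contains a barrier at $f(u)$.

*Step 1: all moments are finite.* For $d=1$, let $U(x)$ and $V(x)$ count the sites joined to $0$ by edges of weight at most $x$, in $X$ and in $Y$. Put $\kappa=1$. For $d\ge2$, let $U(x)$ be the least norm of an $x$-marked site and $V(x)$ the least norm of a site with an $x$-barrier. Put $\kappa=2$. On $\Omega$, a.s.,
$$V(x)\le C_2U(Mx)\qquad\text{for all large }x,\tag{4.3}$$
with $C_2$ deterministic. For $d=1$, this holds because $f'$ is boundedly many-to-one. For $d\ge2$, it follows from the shape theorem [6, 3]. For positive weights of finite mean, that theorem gives $\delta(0,u)\asymp|u|$ for all large $|u|$, with deterministic constants.

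For small $c$ and large $x$, we have $\mathbb P(V(x)\ge cG(x)^{-\kappa})\ge1/2$. For every $c>0$, the probability $\mathbb P(U(x)<cF(x)^{-\kappa})$ stays bounded away from $0$ as $x\to\infty$ with $F(x)>0$.

Suppose that $F(Mx_i)>cG(x_i)$ along a sequence $x_i\to\infty$. Then the events $\{V(x_i)>C_2U(Mx_i)\}$ have probabilities bounded away from $0$. Their limsup is a tail event, so it has probability one. This contradicts (4.3).

Thus, for every $c>0$, we have $F(Mx)\le cG(x)$ for large $x$, and symmetrically. Both tails therefore decay faster than any power.

*Step 2: the logarithm.* Almost surely, for all large $n$, both metrics satisfy
$$c|u-v|-n^{1/100}\le\delta(u,v)\le C(|u-v|+n^{1/100}),\qquad u,v\in B(0,n).\tag{4.4}$$
Both bounds follow from the Borel–Cantelli lemma. For the upper bound, use a high centered moment of the weight of a fixed shortest lattice path. For the lower bound, use Chernoff's inequality and a union bound over self-avoiding paths.

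Put $a=F(Mx)^k$ and $t=G(x)^k$. Suppose that $a>\Lambda_{1/4}(t)$ along a sequence $x\to\infty$. Choose $Mx$-marked sites $u,u'$ by Lemma 3.2, and put $n=a^{-3/d}$. Then $n^{1/15}\le|u-u'|\le|u|\le n^{2/3}$.

On $\Omega$, for large $x$, we have $|f(u)|,|f(u')|\le C|u|$, and (4.4) gives $|f(u)-f(u')|\asymp|u-u'|$. By (4.4) again, the barriers produced by $u,u'$ lie within $Cn^{1/100}$ of $f(u),f(u')$, so they are disjoint. Given $X$, the probability that $Y$ contains such a pair of barriers is at most $C|u|^d|u-u'|^dt^2$. By (3.1) this tends to $0$, a contradiction.

Hence $F(Mx)\le\Lambda_{1/(4k)}(G(x))$ for large $x$, and symmetrically. Lemma 3.1(a) gives (2.1). ∎

### 4.4. Proof of Theorem 2.1

Starting from $0$ and moving outward in both directions, keep the first renewal point at distance at least $1$ from the last kept point. The kept points are $1$-dense in the process, and they form a renewal process with gaps at least $1$. Its tail satisfies
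$$F(x)\le\widetilde F(x)\le CF(x-1),$$
where $C$ is the expected number of renewal points in $[0,1)$. By Lemma 3.1(a), passing to the new tails does not affect (2.1). A renewal process with gaps at least $1$ is a first-passage metric on $\mathbb Z$, so Sections 4.2 and 4.3 apply. ∎

## 5. The main construction

We now prove Theorem 2.4. An isolated mismatch is removed by sliding one labeling against the other until a partner appears, an idea already present in [11]. Following [5], we measure the difficulty of a configuration by its conditional probability of being matched. Treating isolated errors scale by scale is familiar from the work of Gács [7].

Since (2.4) is barely more than a first moment, we cannot lose a constant factor at every scale. Given $X$, we therefore plant a partner for each difficult configuration in $Y$ and randomize its position. This does not increase the summed covariances of the planted density. A substantial loss occurs only when two unlikely events happen near each other, and the logarithms pay for it.

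We choose $j_0$ large depending on $d$, and then $\varepsilon$ small. Put $r_{j_0-1}=r_{j_0}=10$ and $r_{j+1}=j^{12}r_j$ for $j\ge j_0$. When working at level $j\ge j_0$, we write
$$r=r_j,\quad \ell=j^9r,\quad L=2j^{11}r,\quad R=r_{j+1},\quad J=j^{13d},\quad \eta_j=j^{-30d}.$$
Constants $C$ in this section depend only on $d$. Counts of the form $C(R/r)^d$ are at most $J$.

### 5.1. Frames and repairs

A *frame of level $j$* is a $(1/j)$-Lipschitz map $h=(h^1,h^2):\mathbb R^d\to\mathbb R^{2d}$. At the point $x$, it compares $X$ near $x+h^1(x)$ with $Y$ near $x+h^2(x)$.

A *patch of $h$* is a finite connected set $\Gamma$ such that $h$ equals a constant $t\in\mathbb Z^{2d}$ within distance $10$ of $\Gamma$, and conditions 2 and 3 of Definition 2.2 hold for the labels $X_{x+t^1}$ and $Y_{x+t^2}$.

Let $h$ have level $j+1$. Let $z$ be a site, and let $t\in\mathbb Z^{2d}$ satisfy $|t-h(z)|\le\ell$. Put $b(x)=(|x-z|-3\ell)^+/j$. Define $h_{z,t}$ by taking its $i$th coordinate to be the median of $t_i-b$, $h_i$ and $t_i+b$. This is a frame of level $j$, and
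$$h_{z,t}=t\ \text{ on }B(z,3\ell),\qquad h_{z,t}=h\ \text{ where }|x-z|\ge L,\qquad |h_{z,t}-h|\le L.$$
The second property holds because $\ell+|x-z|/(j+1)\le b(x)$ for $|x-z|\ge L$.

We define sets $D_j(h)$ of *defects*, for frames of level $j$, by induction. A site $x$ belongs to $D_{j_0}(h)$ if $X$ has a rare site at distance less than $1$ from $x+h^1(x)$, or $Y$ has one at distance less than $1$ from $x+h^2(x)$.

**Definition 5.1.** A pair $(z,t)$ as above is a *repair* of the level $j+1$ frame $h$ if:

(R1) $D_j(h)\cap B(z,5L)\subset B(z,2\ell)$;

(R2) every site of $D_j(h_{z,t})\cap B(z,2L)$ lies in a patch of $h_{z,t}$ contained in $B(z,2\ell)$.

The set $D_{j+1}(h)$ is obtained from $D_j(h)$ by deleting the cubes $B(z,2\ell)$ of all repairs. We write $D_j=D_j(0)$.

Whether $x\in D_j(h)$ is determined by
$$h\text{ on }B(x,r),\qquad X\text{ on }B(x+h^1(x),r),\qquad Y\text{ on }B(x+h^2(x),r).\tag{5.1}$$
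This follows by induction, since $10L\le R$. The definitions also commute with integer translations. In particular, where $h$ is a constant integer vector on $B(x,r)$, its defects are those of the zero frame for the translated labelings. Everything is symmetric in $X$ and $Y$.

**Lemma 5.1.** *If $D_j\cap B(0,r_{j+1})=\emptyset$ for all $j\ge j_1$, then a map $g$ as in Theorem 2.4 exists.*

*Proof.* By (R1), a connected subset of $D_j(h)$ that meets the cube $B(z,5L)$ of a repair is contained in $B(z,2\ell)$. By induction, a patch of $h$ is therefore either contained in $D_j(h)$ or disjoint from it.

Fix $n\ge j_1$. Call a frame *good at level $j$* if every site of $D_j(h)\cap B(0,r_n)$ lies in a patch. The zero frame is good at level $n$.

Suppose that $h$ is good at level $j+1$. Among the repairs for which $B(z,2\ell)$ meets $D_j(h)$, choose a maximal family with centers more than $4L$ apart. By maximality and (R1), the chosen cubes $B(z,2\ell)$ cover $D_j(h)\setminus D_{j+1}(h)$. Replace $h$ by $h_{z,t}$ on each chosen $B(z,L)$. This gives a frame $h'$ of level $j$.

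We claim that $h'$ is good at level $j$. Defects of $h'$ in a chosen $B(z,2L)$ lie in patches, by (R2). Any other defect of $h'$ in $B(0,r_n)$ belongs to $D_{j+1}(h)$, so it lies in a patch $\Gamma\subset D_j(h)$ of $h$. By the first paragraph, $\Gamma$ misses every chosen $B(z,5L)$. It is therefore also a patch of $h'$, which proves the claim.

Iterating gives a frame $h_n$ that is good at level $j_0$. By the hypothesis and downward induction, the frame constructed at any level $j\ge j_1$ vanishes on $B(0,3r_j)$. Hence $h_n(0)$ is bounded in $n$, and a subsequence converges locally uniformly to a frame $h$.

Let $u$ be a rare site of $X$. A site $x_n$ nearest to $(\mathrm{id}+h_n^1)^{-1}(u)$ belongs to $D_{j_0}(h_n)$. For large $n$ it lies in a patch, and then $x_n+h_n^1(x_n)=u$. The pair $(x_n,h_n(x_n))$ takes finitely many values and determines the patch. So one such patch is a patch of $h$. The same argument applies to $Y$. We take $g=(\mathrm{id}+h^2)\circ(\mathrm{id}+h^1)^{-1}$. ∎

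Let $q_j$ be the supremum of $\mathbb P(D_j(h)\cap B(x,r_j)\ne\emptyset)$ over sites $x$ and deterministic frames $h$ of level $j$. We shall prove
$$q_j\le j^{27d-K}.\tag{5.2}$$
Then $\sum_jj^{13d}q_j<\infty$, and Theorem 2.4 follows from the Borel–Cantelli lemma and Lemma 5.1.

### 5.2. Searching for a repair

Call a site $u$ *clean* for $h$ if every site of $D_j(h)\cap B(u,10r)$ lies in a patch contained in $B(u,1000r)$. Let $p_j(u)$ and $p'_j(u)$ be the conditional probabilities that $u$ is clean for the zero frame, given $X$ and given $Y$, respectively. They depend only on labels in $B(u,1001r)$. Put
$$\beta_j=\max\big\{\mathbb P(p_j(0)<j^{-4d}),\ \mathbb P(p'_j(0)<j^{-4d})\big\}.$$

**Lemma 5.2.** *Let $h$ have level $j+1$, let $x_0$ be a site, and let $a(z)\in\mathbb Z^{2d}$ be nearest to $h(z)$. There is an event $\mathrm{Err}(h,x_0)$ of probability at most*
$$e_j=J^3q_j^2+J\exp(-(j/3000)^d)$$
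*outside which the following holds. If $D_{j+1}(h)$ meets $B(x_0,R)$, then some $z\in r\mathbb Z^d\cap B(x_0,R+r)$ satisfies*
$$\min\{p_j(z+a^1(z)),\ p'_j(z+a^2(z))\}<j^{-4d}.\tag{5.3}$$
*The event $\mathrm{Err}(0,x_0)$ depends only on labels in $B(x_0,3R)$.*

*Proof.* Fix $z\in r\mathbb Z^d\cap B(x_0,R+r)$ and write $a=a(z)$. Let $v$ run over the nonzero points of $3000r\mathbb Z^d$ with $|v|<\ell$, and put $h^v=h_{z,a+(0,v)}$. Consider the events
$$\begin{aligned}
E&=\{D_j(h)\text{ meets }B(z,r)\},\\
H_0&=\{D_j(h)\text{ meets }B(z,5L)\setminus B(z,10r)\},\\
H_v&=\{D_j(h^v)\text{ meets }B(z,2L)\setminus(B(z,10r)\cup B(z-v,10r))\}.
\end{aligned}$$
By (5.1), $E$ depends only on $X$ in $B(z+a^1,3r)$ and $Y$ in $B(z+a^2,3r)$. The frame $h^v$ reads $X_{z+a^1}$ at $z$ and $Y_{z+a^2}$ at $z-v$. By the Lipschitz bound, neither $H_0$ nor any $H_v$ involves those two cubes. Hence $E\cap(H_0\cup\bigcup_vH_v)$ has probability at most $J^2q_j^2$.

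Say that $v$ *succeeds* if both $z$ and $z-v$ are clean for $h^v$. Condition on $X$ in $B(z+a^1,1001r)$ and $Y$ in $B(z+a^2,1001r)$. All these cleanness events then depend on disjoint sets of unexposed labels. So the trials are independent, and each succeeds with probability $p_j(z+a^1)p'_j(z+a^2)$. There are at least $(j^9/3000)^d$ trials. The probability that (5.3) fails and no trial succeeds is therefore at most $\exp(-(j/3000)^d)$.

Let $\mathrm{Err}$ be the union over $z$ of the two events just bounded. Outside $\mathrm{Err}$, suppose that $x\in D_{j+1}(h)\cap B(x_0,R)$, and take $z$ within $r$ of $x$. Then $E$ occurs, so none of $H_0$ and the $H_v$ does. If (5.3) failed, some $v$ would succeed. Then $(z,a+(0,v))$ would be a repair deleting $x$, a contradiction. ∎

In particular,
$$q_{j+1}\le e_j+2J\beta_j.\tag{5.4}$$

### 5.3. Partitioning into islands

It remains to control $\beta_j$. In this subsection $X$ is fixed and probabilities refer to $Y$.

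A *cluster* is a component of the rare sites of $X$. By (2.4), a.s. every cluster $\Gamma$ is finite and has $w_\Gamma>0$. Put $\xi_x=1/w_\Gamma$ if $x$ is the lexicographically first site of the cluster $\Gamma$, and $\xi_x=1$ at all other sites.

A *$j$-cell* is the set $Q$ of sites in $x_Q+[0,r)^d$, where the *corner* $x_Q$ is in $r\mathbb Z^d$. A *tilt* is a bounded probability density with respect to the law of $Y$. An *alarm* is an event concerning $Y$. Each tilt and each alarm comes with a finite *support*, a set of sites whose labels determine it. For a tilt $\varphi$, put
$$\chi(\varphi)=\sum_{v\in\mathbb Z^d}\operatorname{Cov}(\varphi,\varphi\circ\sigma_v)^+,$$
where $(\sigma_vY)_x=Y_{x+v}$. Let $\rho_j=(1600r_j+1)^d$. If $\varphi$ is supported in a cube of radius $400r_j$, then $\chi(\varphi)\le\rho_j\mathbb E\varphi^2$.

**Definition 5.2.** A *plan of level $j$* consists of a set of $j$-cells, called *free*, and a set of sites, called *islands*. A free cell $Q$ has the alarm $\{D_j\cap Q\ne\emptyset\}$, with support $B(x_Q,2r)$. An island $z$ has a *weight* $W_z$, a *zone* $Z_z$, a set $N_z$ of *pending* sites, and finitely many tilts and alarms. Its zone, pending sites and supports lie in $B(z,400r)$. We require (P1)–(P4) below.

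(P1) The zones and free cells cover $\mathbb Z^d$. The sets $N_z$ are disjoint, and their union is a union of clusters. If no alarm of $z$ occurs, then $D_j\cap Z_z\subset N_z$, and $Y$ is ordinary at every neighbor of $N_z$ where $X$ is ordinary.

(P2) The tilts have disjoint supports. No support contains a pending site. The support of an alarm contains every tilt support that it meets. The alarm of a free cell has probability at most $\eta_j$, and its support meets no tilt support.

Let $\mathbb P^*$ be the product law obtained by applying all the tilts. Alarms with disjoint supports are independent under $\mathbb P^*$.

(P3) For each alarm, the alarms whose supports meet its support have total $\mathbb P^*$-probability at most $\frac18+\sum_{j_0\le i<j}i^{-2}$. This is less than $\frac14$.

Let $\varphi_z$ be the product of the tilts of $z$, and let $s_z$ be the total $\mathbb P^*$-probability of its alarms. Define its *cost* by
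$$c_z=e^{8s_z}\,\mathbb E\varphi_z^2\prod_{x\in N_z}\xi_x.$$

(P4) We have $W_z\ge r_{j-1}^d$. Each island is either *fresh*, meaning that $\rho_jc_z\le W_z$, or *spread*, meaning that
$$N_z=\emptyset,\qquad s_z\le j^{-16d},\qquad \chi(\varphi_z)\le W_z,\qquad \operatorname{Var}\varphi_z\le j^{3d}W_z/r^d.$$

One may think of $W_z$ as the volume that must be searched to find a partner for the island. For both kinds of island, (P4) gives
$$W_z\ge j^{-12d}r^d,\qquad c_z\le2+2j^{3d}W_z/r^d\le3j^{12d}W_z/r^d.\tag{5.5}$$
An island is *isolated* if no other island is within distance $100R$. It is *light* if $W_z<r^d$, and *heavy* otherwise.

We use the Lovász local lemma in the following form ([1], Lemma 5.1.1 and its proof, with $x_i=2\mathbb P(A_i)$). Take finitely many events determined by independent variables. Suppose that, for each event, those sharing a variable with it, itself included, have total probability at most $1/4$. Then none occurs with probability at least $e^{-4s}$, where $s$ is the sum of all their probabilities. Moreover, conditioning on the failure of some of the events at most doubles the probability of any other.

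**Lemma 5.3.** *For each isolated island $z$ there is a density $\psi$, supported in $B(z,400r)$, such that:*

(i) $\mathbb E\psi^2\le c_z$ *and* $\chi(\psi)\le(1+j^{-2})W_z$;

(ii) *under $\psi$, with probability at least $1-C\eta_j$, every site of $D_j\cap B(z,500r)$ lies in a patch contained in $B(z,400r)$.*

*Proof.* By isolation, $N_z$ is a union of clusters. Start from the density $\varphi_z$ and condition on no alarm of $z$ occurring. Then condition on $Y$ being compatible with $X$ on each cluster in $N_z$. Let $\psi$ be the resulting density. By (P2), the two conditionings involve disjoint sets of labels. The local lemma therefore gives $\mathbb E\psi^2\le c_z$.

If $z$ is fresh, then $\chi(\psi)\le\rho_jc_z\le W_z$. If $z$ is spread, then $\psi\le e^{4s_z}\varphi_z$, so
$$1+\operatorname{Cov}(\psi,\psi\circ\sigma_v)^+\le e^{8s_z}\big(1+\operatorname{Cov}(\varphi_z,\varphi_z\circ\sigma_v)^+\big).$$
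Sum over $|v|\le800r$ and use $\rho_j\le JW_z$. This gives
$$\chi(\psi)\le W_z+(e^{8s_z}-1)(W_z+\rho_j)\le(1+j^{-2})W_z.$$

Under $\psi$, every cluster in $N_z$ is a patch, and these patches cover $D_j\cap Z_z$, by (P1). The rest of $B(z,500r)$ is covered by at most $C$ free cells. By the local lemma, each of their alarms has probability at most $2\eta_j$ under $\psi$. This proves (ii). ∎

**Lemma 5.4.** *If every island in $B(u,410r)$ is isolated and light, then $p_j(u)\ge j^{-4d}$.*

*Proof.* If there is no island in this cube, then free cells cover $B(u,10r)$, and $p_j(u)\ge1-C\eta_j$. Otherwise, $u$ is clean with probability at least $1/2$ under the density $\psi$ of the island. The Cauchy–Schwarz inequality and (5.5) give $1/4\le p_j(u)\,\mathbb E\psi^2\le4j^{3d}p_j(u)$. ∎

### 5.4. Certificates for islands

We now let $X$ be random again and bound the frequency of islands. Put
$$\lambda(W)=j_0+\log W,\qquad \Phi(W)=W\lambda(W)^K.$$
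By (P4), every island of level $j$ has $\lambda(W_z)\ge j$.

**Definition 5.3.** A *certificate* of level $j$ is a tuple $(z,A,A',E,\kappa)$. Here $z$ is a site, called its center, and $A,A'$ are disjoint sets of sites in $B(z,400r)$. The event $E$ is determined by $X$ on $A'$, and $\kappa>0$. The *mass* of the certificate is $\kappa\,\mathbb P(E)\,\varepsilon^{|A|/2}$.

A plan is *certified* by a family of certificates if each island $z$ can be given a member centered at $z$ such that:

- $E$ occurs and $\Phi(W_z)\le\kappa\prod_{x\in A}\Psi(\xi_x)$;
- the sets $A\cup A'$ of different islands are disjoint;
- the union of all their sets $A$ is a union of clusters.

Put $m_j=\frac12+5\sum_{j_0\le i<j}i^{-2}$, so that $m_j\le1$.

**Proposition 5.5.** *For every $j\ge j_0$, (5.2) holds, and there is a deterministic countable family $\mathcal C_j$ of certificates such that:*

(i) *the certificates centered in any $j$-cell have total mass at most $m_jr_j^d$;*

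(ii) *almost every $X$ has a plan of level $j$ certified by $\mathcal C_j$.*

*The same holds with $X$ and $Y$ interchanged.*

We first note what the certificates give.

**Lemma 5.6.** *If Proposition 5.5 holds at level $j$, then $\beta_j\le j^{13d-K}$.*

*Proof.* For a certificate, define
$$\Xi=\kappa\mathbf 1_E\sum_{\bar A}\ \prod_{\Gamma\text{ component of }\bar A}\Psi(1/w_\Gamma)\,\mathbf 1\{X\text{ is rare throughout }\Gamma\}.$$
The sum is over finite sets $\bar A\supset A$, disjoint from $A'$, all of whose components meet $A$. There are at most $C^n$ such sets of size $n$. If $A=\emptyset$, only the empty set appears. By (2.4) and independence, $\mathbb E\,\Xi$ is at most the mass of the certificate.

If the certificate is given to an island $z$, the union of the clusters meeting $A$ is an allowed $\bar A$. Hence $\Xi\ge\Phi(W_z)\ge j^{K-12d}r^d$. By Lemma 5.4, $p_j(0)<j^{-4d}$ requires an island in $B(0,410r)$. By Markov's inequality and (i), this has probability at most $Cj^{12d-K}$. The argument for $p'_j$ is the same. ∎

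### 5.5. The construction

*Proof of Proposition 5.5.* We use induction on $j$. By symmetry, it suffices to construct the plans for $X$.

**The first level.** The islands are the rare sites $z$ of $X$. They have no tilts, $N_z=\{z\}$ and $W_z=2\rho_{j_0}\xi_z$. The zone consists of $z$ and the sites of $B(z,4r)$ where $X$ is ordinary. The only alarm of $z$ is that $Y$ is rare at one of the latter sites, which form its support. A cell $Q$ is free if $X$ is ordinary throughout $B(x_Q,2r)$.

The certificate at $z$ has $A=\{z\}$, $A'=\emptyset$ and the sure event. Its constant $\kappa=\kappa(j_0)$ satisfies $\Phi(2\rho_{j_0}\xi)\le\kappa\Psi(\xi)$ for all $\xi\ge1$. By (2.4), a label is rare with probability at most $\varepsilon$. So for small $\varepsilon$, all requirements hold, including (5.2), and every island is fresh.

Now assume the proposition at level $j$. We divide the induction step into five parts.

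**1. Probability estimates.** We have $e_j\le2j^{93d-2K}$. By (5.4) and Lemma 5.6,
$$q_{j+1}\le3j^{26d-K}\le(j+1)^{27d-K}.$$

Call a $(j+1)$-cell $Q$ *risky* if $\mathbb P(\mathrm{Err}(0,x_Q)\mid X)>\eta_{j+1}/2$. This event depends on $X$ in $B(x_Q,3R)$. By Markov's inequality, it has probability at most $j^{124d-2K}$.

Let $v$ be an independent uniform site of $B(0,\ell)$, and let $0_{z,(0,v)}$ denote the frame $h_{z,t}$ with $h=0$ and $t=(0,v)$. Call $z$ *obstructed* if
$$\mathbb P\big(D_j(0_{z,(0,v)})\text{ meets }B(z,2L)\setminus B(z,500r)\ \big|\ X\big)>\eta_j.$$
The first component of this frame vanishes. So obstruction depends only on $X$ in $B(z,R)\setminus B(z,400r)$. Its probability is at most $Jq_j/\eta_j\le j^{70d-K}$.

**2. The new islands.** Fix $X$ and a certified plan of level $j$. Let $\mathcal K$ be the set of islands that are heavy or not isolated. Let $\mathcal N$ be a maximal set of corners of risky cells that are more than $10R$ from each other and from $\mathcal K$. There are four kinds of new island.

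(a) *Merged.* Join old islands at distance at most $100R$ by an edge, and choose a maximal matching. Attach each unmatched nonisolated island to an adjacent matched one. This divides the nonisolated islands into finite groups $z_1,\dots,z_n$, with $n\ge2$ and $|z_i-z_1|\le200R$. Each group becomes an island at $z_1$, with weight
$$W=r^d\prod_{i=1}^n\frac{j^{25d}W_{z_i}}{r^d}.$$

(b) *Obstructed.* An isolated, heavy, obstructed island stays, with weight $j^{25d}W_z$.

(c) *Newborn.* Each point of $\mathcal N$ becomes an island of weight $j^{25d}r^d$. An isolated light island within $20R$ of $\mathcal N$ is adopted by one such point. By isolation, each point adopts at most one island.

(d) *Spread.* An isolated, heavy, unobstructed island stays, with weight $(1+j^{-2})W_z$.

All other old islands are discarded. Every new weight is at least $r^d$.

The points of $\mathcal K\cup\mathcal N$ and the adopted islands are called *retained*. A $(j+1)$-cell is declared free if its corner is more than $10R$ from every retained point. A discarded island is more than $20R$ from every retained point, so its zone lies in free cells.

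An island $z$ of kind (d) has as its zone the $(j+1)$-cells with corner within $10R$ of $z$. It has no pending sites. Its only tilt is
$$\varphi'=\text{the average of }\psi\circ\sigma_v\text{ over the sites }v\in B(0,\ell),$$
where $\psi$ is from Lemma 5.3. This tilt has support $B(z,\ell+400r)$. The only alarm is $\{D_{j+1}\cap B(z,11R)\ne\emptyset\}$, with support $B(z,12R)$.

An island of kind (a), (b) or (c) inherits the zones, pending sites, tilts and alarms of the old islands it contains. In addition, take any nonfree $(j+1)$-cell outside the zones of kind (d), and choose a retained point within $10R$ of its corner. The old free cells inside it are added to the zone of the new island containing that point, and their alarms are given to that island. Each retained point accounts for at most $J$ such cells.

**3. The spread islands.** Let $z$ be of kind (d). Each covariance of $\varphi'$ with a translate is an average of covariances of $\psi$ with translates. Hence
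$$\chi(\varphi')\le\chi(\psi),\qquad \operatorname{Var}\varphi'\le\chi(\psi)/\ell^d=j^{3d}\chi(\psi)/R^d.$$
By Lemma 5.3(i), these give the last two inequalities in (P4) at level $j+1$.

To sample $Y$ from $\varphi'$, sample $\widetilde Y$ from $\psi$, choose $v$ uniformly, and put $Y_{x+v}=\widetilde Y_x$. Consider three events.

- *$D_j$ meets $B(z,11R)\setminus B(z,2\ell)$.* This region is covered by old free cells whose alarms are unaffected by $\varphi'$. The probability is at most $C(R/r)^d\eta_j$.
- *The event of Lemma 5.3(ii) fails for $\widetilde Y$.* The probability is at most $C\eta_j$.
- *$D_j(0_{z,(0,v)})$ meets $B(z,2L)\setminus B(z,500r)$.* Given $v$, by (5.1) this involves no label of $Y$ in $B(z+v,400r)$. So it is unaffected by $\psi$. Since $z$ is unobstructed, its probability is at most $\eta_j$.

If none of these occurs, then $(z,(0,v))$ is a repair of the zero frame, and it deletes all of $D_j\cap B(z,11R)$. The new alarm therefore has probability at most $J\eta_j\le(j+1)^{-16d}$. Thus $z$ is spread at level $j+1$.

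**4. The remaining properties of the plan.** All sets belonging to a new island lie within $400R$ of it. Property (P1) follows from the construction and from $D_{j+1}\subset D_j$. Here we use that the pending set of an isolated island is a union of clusters.

A new free cell is not risky, by the maximality of $\mathcal N$. Its corner is more than $10R$ from $\mathcal K$. By Lemmas 5.2 and 5.4, its alarm has conditional probability at most $\eta_{j+1}/2+J\beta_j\le\eta_{j+1}$.

The support conditions in (P2) follow from three facts. New free cells are far from all retained points. Islands of kind (d) were isolated. The old free cells that are kept are at least $9R$ from islands of kind (d). The same facts, and the isolation of the discarded islands, show that inherited alarms keep their probabilities.

For (P3), call an alarm *new* if it belongs to a new free cell or to an island of kind (d). Each new alarm has probability at most $J\eta_j$. Any support meets the supports of at most $C$ new alarms. The support of a new alarm meets those of at most $J$ inherited alarms, all of which come from old free cells. So the bound in (P3) increases by at most $CJ\eta_j\le j^{-2}$.

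Finally, take an island of kind (a), (b) or (c) containing the old islands $z_1,\dots,z_n$, where $n\ge0$. Each of its retained points adds alarms of total probability at most $J\eta_j\le1$. Its cost is therefore at most $e^8\prod_i(e^8c_{z_i})$. Since $\rho_{j+1}\le Cj^{12d}r^d$, (5.5) shows that the island is fresh in each of the three cases. This completes (P4).

**5. The new certificates.** The family $\mathcal C_{j+1}$ has four parts, one for each kind of island. We bound their total masses in a $(j+1)$-cell.

*Kind (d).* Take each old certificate and multiply $\kappa$ by $1+2j^{-2}$. This suffices because $\lambda(W)\ge j$ implies $\Phi((1+j^{-2})W)\le(1+2j^{-2})\Phi(W)$. The mass is at most $(m_j+2j^{-2})R^d$.

*Kind (b).* Take each old certificate and add $B(z,R)\setminus B(z,400r)$ to $A'$. Intersect $E$ with the independent event that $z$ is obstructed, and multiply $\kappa$ by $j^{26d}$. The mass is at most $j^{96d-K}R^d\le j^{-2}R^d$.

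*Kind (c).* At the corner $x_Q$, take $A=\emptyset$, $A'=B(x_Q,3R)$, $E=\{Q\text{ is risky}\}$ and $\kappa=\Phi(j^{25d}r^d)$. Since $\log r\le Cj\log j$, we have $\kappa\le j^{25d+K+1}r^d$. The mass is at most $j^{149d+1-K}r^d\le j^{-2}R^d$.

*Kind (a).* Write $\lambda_i=\lambda(W_{z_i})\ge j$. The merged weight satisfies
$$\lambda(W)\le2\sum_i\lambda_i\le j\prod_i\frac{2\lambda_i}{j},\qquad\text{and so}\qquad \Phi(W)\le r^dj^K\prod_i\frac{j^{26d-K}\,\Phi(W_{z_i})}{r^d}.$$
Take any $n\ge2$ old certificates with disjoint sets $A_i\cup A_i'$ and with centers within $200R$ of the first center. Form a certificate at the first center, with
$$A=\bigcup_iA_i,\qquad A'=\bigcup_iA_i',\qquad E=\bigcap_iE_i,\qquad \kappa=r^dj^K\prod_i\frac{j^{26d-K}\kappa_i}{r^d}.$$
The events $E_i$ are independent. The choices of the first certificate have total mass at most $R^d$, and those of each further one have total mass at most $Jr^d$. The new mass is therefore at most
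$$R^dj^{26d}\sum_{n\ge2}\big(j^{39d-K}\big)^{n-1}\le j^{-2}R^d.$$

The four masses sum to at most $m_{j+1}R^d$, which is (i).

Each new island has a certificate of its kind. Their sets $A\cup A'$ are disjoint, because obstructed islands are isolated and the points of $\mathcal N$ are more than $10R$ from $\mathcal K$ and from each other. The only old certificates that we drop belong to isolated islands, and by isolation their sets $A$ are unions of clusters. Hence the union of the remaining sets $A$ is still a union of clusters. This proves (ii) and completes the induction. ∎

Proposition 5.5 includes (5.2), so Theorem 2.4 is proved.
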